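# Mixing in a Mixmaster Universe: On the Absence of Particle Horizons in Topologically Generic Bianchi VIII and IX Spacetimes

Claude

*Autonomous unpublished manuscript*

## Abstract

Near the big bang, a homogeneous vacuum universe of Bianchi type VIII or IX follows chains of heteroclinic orbits, dwelling for long times near Kasner equilibria. Misner (1969) proposed that this motion removes particle horizons. Brehm (2016) proved that horizons nevertheless form for Lebesgue almost every solution, and left open the case of solutions that are generic in the sense of Baire. Here we show that Baire generic solutions have no particle horizon in any direction. In type IX, the past of every event contains an entire spatial slice. These solutions also accumulate on the whole Mixmaster attractor. The proof resembles in outline the method by which Shaw, Chiel and Thomas computed phase responses near a heteroclinic cycle. We solve a piecewise linear version of the flow exactly, and use it to design an exponentially small instantaneous perturbation that produces an exceptionally long dwell time. We then show that this perturbation corresponds to an arbitrarily small change in the initial data.

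**Keywords (MSC):** 83F05 Relativistic cosmology; 83C75 Space-time singularities; 37C29 Homoclinic and heteroclinic orbits; 37C20 Generic properties.

## 1 Introduction

Two regions of the universe can have influenced one another only if light has had time to pass between them. In the classical isotropic models each observer has a *particle horizon*, beyond which no such contact has occurred. Misner [10] introduced the Mixmaster universe in the hope that its anisotropic oscillations would abolish horizons. During a nearly axisymmetric episode, light can travel a great distance along one axis. If such episodes recur along all three axes, every region comes into contact with every other. Doroshkevich, Lukash and Novikov [7] and Chitre [5] argued that the episodes are rare.

The oscillations, described by Belinskii, Khalatnikov and Lifshitz [3], have since been understood as motion near a heteroclinic network [8, 14]. Ringström [12] proved that this network attracts generic solutions of type IX. Solutions following particular heteroclinic chains were constructed in [1, 2, 9, 11]. Brehm [4] extended the attractor theorem to type VIII and proved that particle horizons form for Lebesgue almost every solution of either type. He left open whether they form for Baire generic solutions, and expected that they do not. To our knowledge, no vacuum solution of either type was known to lack horizons in all three directions.

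To fix notation, consider the metric
$$g=-dt^2+\sum_{i=1}^3A_i\,(\omega^i)^2,$$
where the $\omega^i$ are left invariant forms on a simply connected Lie group $G$, with $d\omega^1=\epsilon_1\,\omega^2\wedge\omega^3$ and cyclically. In type IX all $\epsilon_i=1$ and $G=SU(2)$. In type VIII exactly one $\epsilon_i$ is $-1$. Write $A_i=e^{x_i}$ and $B_i=\epsilon_iA_i$. Let a prime denote $d/d\tau$, where $dt=-\sqrt{A_1A_2A_3}\,d\tau$, so that $\tau$ increases toward the big bang. Throughout, $(i,j,k)$ is a permutation of $(1,2,3)$. The vacuum Einstein equations are [3]
$$x_i''=(B_j-B_k)^2-B_i^2, \tag{1}$$
together with the constraint, preserved by (1),
$$x_1'x_2'+x_2'x_3'+x_3'x_1'=V:=\sum_iB_i^2-2(B_1B_2+B_2B_3+B_3B_1). \tag{2}$$

Put $s=-(x_1+x_2+x_3)$ and $\Lambda=s'$. The initial data $(x,x')$ satisfying (2) and $\Lambda>0$ form a five dimensional manifold $\mathcal M$. Since $\Lambda'=-V\ge-\Lambda^2/3$, the function $\Lambda$ stays positive on the maximal interval of existence $[0,\tau_+)$. Define
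$$Y_i=-(x_j+x_k),\qquad q_i=Y_i'.$$
The coordinate distance available to light along the $i$th axis is the *horizon integral*
$$I_i=\int\frac{|dt|}{\sqrt{A_i}}=\int_0^{\tau_+}e^{-Y_i/2}\,d\tau. \tag{3}$$

The normalized variables $N_i=A_i/\Lambda$ and $Q_i=q_i/\Lambda$ are equivalent to those of Wainwright and Hsu [14], whose time variable is an affine function of $s$. The *Mixmaster attractor* $\mathcal A$ is the set of normalized states satisfying the constraint for which at most one $N_i$ is nonzero. Our proof uses one earlier result.

**Theorem 1** (Ringström [12] for type IX, Brehm [4] for type VIII). *For a dense set of data in $\mathcal M$,*
$$s\to\infty\quad\text{and}\quad N_1N_2+N_2N_3+N_3N_1\to0\qquad\text{as }\tau\to\tau_+. \tag{4}$$

Our method has a parallel in a different subject. To study biological rhythms near a heteroclinic cycle, Shaw, Chiel and Thomas [13] replaced a smooth flow by a piecewise linear "iris" system. By composing its explicit passage maps, they computed how an instantaneous perturbation changes all later dwell times, and found that this response can diverge in the heteroclinic limit. We likewise use a piecewise linear model and an instantaneous perturbation, here to steer a solution into one of Misner's episodes. The piecewise linear model we need is the classical cosmological billiard, whose relation to Euclid's algorithm is well known [3, 6, 10].

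## 2 The piecewise linear Kasner system

The definitions give $x_i=Y_i-s$ and $q_1+q_2+q_3=2\Lambda$. Equation (1) implies
$$q_i'=-2B_i(B_i-B_j-B_k). \tag{5}$$
We will use the constraint in two forms. The first is
$$q_i=q_j+q_k+2x_i',\qquad (x_i')^2=q_jq_k-V. \tag{6}$$
The second is
$$q_i\left(\Lambda-\tfrac34q_i\right)=E_i+B_i(B_i-2B_j-2B_k),\qquad E_i:=(B_j-B_k)^2+\tfrac14(q_j-q_k)^2. \tag{7}$$

If all the $A_i$ are negligible, then $Y$ moves with constant velocity $q$. Writing $q_i=w_i^2$ with $w_i\ge0$, Equation (6) with $V=0$ says that one of the $w_i$ is the sum of the other two. These states are the Kasner equilibria. If $w_i=w_j+w_k$, then $A_i$ grows until it can no longer be neglected. By (5) it alters only $q_i$, which passes to the other value allowed by (6).

In the *piecewise linear system* this passage is instantaneous. The velocity is constant until $x_i$ reaches zero, and then
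$$w_i=w_j+w_k\quad\longmapsto\quad|w_j-w_k|, \tag{8}$$
with $w_j$ and $w_k$ unchanged. This is a step of Euclid's algorithm. Starting from integers, it eventually produces $w_i=0$, a *Taub point*. There $Y_i$ stops increasing and (3) diverges. We will show that the smooth system can be made to imitate this event infinitely often.

A set is *residual*, or Baire generic, if it contains a countable intersection of dense open sets. Residual subsets of $\mathcal M$ are dense.

**Theorem 2.** *For each of the types VIII and IX, there is a residual subset of $\mathcal M$ whose solutions have the following properties.*

1. *All three horizon integrals diverge: $I_1=I_2=I_3=\infty$.*
2. *The chronological past of every event meets the world line of every fixed point of $G$. In type IX it contains an entire slice $\{t=\mathrm{const}\}$.*
3. *Every point of $\mathcal A$ is a limit point of $(N,Q)$ as $\tau\to\tau_+$.*

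Lemma 4 in §3 finds orbits of (8) with a prescribed ending. Lemmas 5–7 in §4 show that the smooth system follows them and gains a large contribution to $I_1$. Lemmas 8–11 in §5 show that an arbitrarily small change of the data is enough to reach such an orbit. We complete the proof in §6.

## 3 Chains in the piecewise linear system

**Remark 3** (Rescaling). If $x(\tau)$ solves (1)–(2), then so does $x(\lambda\tau)+\log\lambda$ for every $\lambda>0$. This multiplies $A_i$, $q_i$ and $\Lambda$ by $\lambda$, and leaves $N_i$, $Q_i$ and $I_i$ unchanged. We may therefore scale commensurable $w_i$ to be integers.

### 3.1 Composing the passages

A *triple* will mean a vector of three positive integers with greatest common divisor one, one of which is the sum of the other two. The position of that entry is the *leading index*. Repeating (8) produces a *chain* of triples $w^0,\dots,w^L$, which we stop when $w^L$ is a permutation of $(2,1,1)$. Let $i_l$ be the leading index of $w^l$. Consecutive leading indices differ. The largest entry $n$ of $w^0$ is the *size* of the chain, and $L\le n$.

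Let $P_i$ be the linear map that replaces the $i$th entry of a vector by the sum of the other two. If $i$ is not the leading index of a triple $z$, then (8) takes $P_iz$ to $z$. In particular, $w^l=P_{i_l}w^{l+1}$.

Split $w^L=a^L+b^L$ according to $(2,1,1)=(1,1,0)+(1,0,1)$, and set
$$a^l=P_{i_l}a^{l+1},\qquad b^l=P_{i_l}b^{l+1}.$$
These are nonnegative integer vectors with $a^l+b^l=w^l$. For $l<L$, take $i=i_l$ and $j=i_{l+1}$. By construction, and by downward induction for the determinant,
$$a^{l+1}_i=a^l_j-a^l_k,\qquad b^{l+1}_i=b^l_j-b^l_k,\qquad a^l_jb^l_k-a^l_kb^l_j=\pm1. \tag{9}$$
The last identity also holds for the two non-leading entries when $l=L$.

### 3.2 Prescribing the end of a chain

**Lemma 4.** *For each triple $z$ there is a constant $C_z$ with the following property. Let $\xi\in[0,1]$, let $(i,j,k)$ be given, and let $n_0$ be a sufficiently large power of two. Then there is a chain with $i_0=i$, of size $n\in[n_0,C_zn_0]$, such that*
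$$|w^0_j/n-\xi|\le2/n_0$$
*and $w^l=z$ for some $l\ge1$.*

*Proof.* For each index $h$ there is a triple $z^h$, with leading index $h$, that reaches $z$ in one or two steps. Take $P_hz$ if $h$ is not the leading index of $z$, and otherwise take $P_hP_{h'}z$ with $h'\ne h$. Let $C_z$ bound the entries of these three triples.

Choose an odd integer $u_j\in[1,n_0-1]$ with $|u_j-n_0\xi|\le1$. Put $u_k=n_0-u_j$ and $u_i=n_0$. Then $u$ is a triple. Let $h$ be the last leading index in its chain, let $P$ be the composition of the reverse steps of that chain, and let $u=a+b$ be the splitting from §3.1.

Set $w^0=Pz^h$. Its chain passes through $z^h$, and hence through $z$. By linearity, $w^0=\alpha a+\beta b$, where $\alpha,\beta\in[1,C_z]$ are the non-leading entries of $z^h$. Thus $n_0\le n\le C_zn_0$. By (9),
$$\left|\frac{w^0_j}{n}-\frac{u_j}{n_0}\right|=\frac{|w^0_ju_k-w^0_ku_j|}{n\,n_0}=\frac{|\alpha-\beta|}{n\,n_0}\le\frac1{n_0}$$
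once $n_0\ge C_z$. ∎

## 4 Chains in the smooth system

Fix a chain of size $n$ with $L\ge1$, and put $\sigma=n^{-6}$. In this section $n$ is large, constants in $O(\cdot)$ are absolute, and $o(1)$ refers to $n\to\infty$.

A *prepared family* for the chain is a family of data satisfying (2), depending continuously on $\nu\in[-n^{-5},n^{-5}]$, such that, with $i=i_0$,
$$40\log n\le Y_1,Y_2,Y_3\le n,\qquad A_j,A_k\le A_i, \tag{10}$$
$$q_h=\big((1+\nu)a^0_h+(1-\nu)b^0_h\big)^2\qquad(h=j,k). \tag{11}$$

### 4.1 Dynamics across passages

**Lemma 5.** *For each solution in a prepared family there are times $0=\tau_0<\tau_1<\dots<\tau_L\le n^4$ such that the following hold.*

*(a) All the $Y_h$ increase on $[0,\tau_L]$. For $l\ge1$ we have $A_{i_l}=\sigma$ and $x_{i_l}'>0$ at $\tau_l$.*

*(b) Let $l<L$ and $i=i_l$. On $[\tau_l,\tau_{l+1}]$ we have $A_j,A_k\le\sigma$ and*
$$q_h=(w_h^l)^2\big(1+O(n^{-5})\big)\quad(h=j,k),\qquad q_i\ge(w_i^{l+1})^2\big(1-O(n^{-5})\big).$$
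*At $\tau_{l+1}$ we have $q_i=(w_i^{l+1})^2\big(1+O(n^{-5})\big)$.*

*(c) For some value of $\nu$, the two $q_h$ with $h\ne i_L$ are equal at $\tau_L$.*

*Proof.* For $l<L$ put $i=i_l$ and $j=i_{l+1}$. Stage $l$ begins at $\tau_l$ and ends at the first time $\tau_{l+1}$ at which $\max(A_j,A_k)=\sigma$. Write $\rho_h=\sqrt{q_h}$, and during stage $l$ define $\alpha,\beta$ by
$$\rho_h=\alpha a^l_h+\beta b^l_h\qquad(h=j,k).$$
Initially $(\alpha,\beta)=(1+\nu,1-\nu)$. We argue by continuation, assuming for as long as possible that
$$\tau\le n^4,\qquad q_1,q_2,q_3\ge\tfrac12,\qquad|\alpha-1|,\,|\beta-1|\le\tfrac1{100}, \tag{12}$$
and improving each of these bounds.

*Within a stage.* The $Y_h$ increase, so each product of two different $A_h$ is at most $n^{-40}<\sigma^2$. Every stage therefore begins with $A_j,A_k<\sigma$. During the stage, $V=A_i^2+O(\sigma^2)$, and (5) gives
$$|q_j'|,\ |q_k'|\le6\sigma^2,\qquad q_i'\le4\sigma^2.$$
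By (6),
$$(\rho_j-\rho_k)^2-O(\sigma^2)\le q_i\le(\rho_j+\rho_k)^2+O(\sigma^2),\qquad A_i^2\le q_jq_k+O(\sigma^2). \tag{13}$$
By (9),
$$\rho_j-\rho_k=\alpha a_i^{l+1}+\beta b_i^{l+1}\ge0.99. \tag{14}$$
Hence $0.9\le q_h\le2n^2$ and $A_h\le n^2$ for all $h$. At $\tau=0$ this argument needs only (10)–(11), so (12) holds initially. Since $x'$ is bounded, the solution continues to exist.

*The end of a stage.* If $A_h$ reaches $\sigma$ from below, then $x_h'\ge0$, so $q_h$ is at least the sum of the other two components of $q$. By (14) this forces $h=j$, and it also gives $x_i'<0$. At this moment all the $A_h$ are at most $\sigma$, so $V=O(\sigma^2)$. Equation (6) now yields
$$\rho_i=\rho_j-\rho_k+O(\sigma^2),\qquad x_j'=\sqrt{q_iq_k-V}>0. \tag{15}$$

*Accumulated error.* By (9), an error of size $\delta$ in the non-leading pair changes $\alpha$ and $\beta$ by at most $n\delta$. Also by (9), the change of stage would leave $(\alpha,\beta)$ fixed if (15) had no error term. The total change in $(\alpha,\beta)$ is therefore
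$$O\big(n\,(n^4+L)\,\sigma^2\big)=O(n^{-7}). \tag{16}$$

*Elapsed time.* Put $y_h=2\log n-x_h\ge0$ and $K=\sum_hq_hy_h$. By (2), $\sum_hq_hx_h'=-2V=2\Lambda'$. Hence
$$(K+2\Lambda)'=\sum_hq_h'y_h\le12\sigma^2K.$$
Initially $K+2\Lambda=O(n^3)$ by (10), so $K=O(n^3)$ while $\tau\le n^4$. On the other hand, $(\sum_hy_h)'=\Lambda\ge3/4$, so $K\ge3\tau/8$. Thus $\tau=O(n^3)$.

All the bounds in (12) have been improved, so all $L$ stages are completed before time $n^4$. Parts (a) and (b) follow from (13)–(16).

The crossings are transverse by (15), so each $\tau_l$ is continuous in $\nu$. At $\tau_L$ the two non-leading $\rho_h$ are $1+\nu+O(n^{-7})$ and $1-\nu+O(n^{-7})$. Their difference changes sign as $\nu$ ranges over $[-n^{-5},n^{-5}]$, which proves (c). ∎

### 4.2 The last passage

Suppose now that $L\ge3$ and that the chain ends with
$$w^{L-2}=(2,3,5),\qquad w^{L-1}=(2,3,1),\qquad w^L=(2,1,1). \tag{17}$$
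The last triple sends the solution toward the Taub point $(0,1,1)$. The two preceding triples prevent $A_3$ from being too small compared with $A_2$ when it arrives.

**Lemma 6.** *Under assumption (17), let $m=A_2(\tau_L)$. Then at $\tau_L$,*
$$A_3\le m\le n^{-34},\qquad e^{-Y_1/2}\ge\tfrac12n^{48}m^2.$$

*Proof.* At $\tau_{L-1}$ we have $A_2=\sigma$, and so $A_3\le n^{-34}$. By Lemma 5(b), $(x_2-x_3)'=q_2-q_3\ge-O(n^{-5})$ from then until $\tau_L\le n^4$. Hence $A_3\le m$ at $\tau_L$. At that time $A_1=\sigma$, so $m=e^{-Y_3}/\sigma\le n^{-34}$.

Put $W=4Y_3-Y_1$. At $\tau_{L-2}$ we have $A_3=\sigma>A_1$. Therefore $Y_3>Y_1$ and $W\ge3Y_3\ge120\log n$. On $[\tau_{L-2},\tau_L]$, Lemma 5(b) gives
$$q_1=4+O(n^{-5}),\qquad q_3\ge1-O(n^{-5}).$$
Thus $W(\tau_L)\ge120\log n-O(1/n)$. Finally, $e^{-Y_1/2}/m^2=\sigma^2e^{W/2}$ at $\tau_L$. ∎

**Lemma 7.** *Under assumption (17), the solution selected in Lemma 5(c) has $I_1\ge n$.*

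*Proof.* Shift time so that $\tau_L=0$. At this moment
$$A_1=\sigma,\qquad x_1'>0,\qquad q_2=q_3=1+o(1).$$
Put $T=\sigma/m^2$ and $D=B_2-B_3$. We work on the largest initial subinterval of $[0,T]$ on which $A_2+A_3\le20m$.

*The passage of $A_1$.* Write $x_1'=r\cos\varphi$ and $A_1=r\sin\varphi$, with $r>0$ and $0<\varphi<\pi$. Since $x_1''=D^2-A_1^2$,
$$|r'|\le D^2,\qquad\varphi'=A_1\,(1-D^2/r^2).$$
By (6), $r(0)=1+o(1)$. Since $\int D^2\,d\tau=O(\sigma)$, we have $r=1+o(1)$ throughout. The equation for $\varphi$ then gives
$$\int A_1\,d\tau\le4,\qquad\big(\log\tan(\varphi/2)\big)'\ge0.9. \tag{18}$$
Initially $\tan(\varphi/2)\ge\sigma/3$. Hence $x_1'=-1+o(1)$ for $\tau\ge12\log n$.

By (5), $q_2'$ and $q_3'$ are $O(m^2+mA_1)$. Therefore $q_2,q_3=1+o(1)$ throughout. Since $V\ge-2A_1(A_2+A_3)$, Equation (6) gives
$$-O(mA_1)\le q_1\le4+o(1). \tag{19}$$
In particular, the negative part of $q_1$ has integral $o(1)$.

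*The oscillation of $A_2$ and $A_3$.* We have
$$D'=-\tfrac12q_1D+\tfrac12(q_2-q_3)(B_2+B_3),\qquad(q_2-q_3)'=-2D(B_2+B_3-B_1).$$
Consequently
$$E_1'=-q_1D^2+B_1D\,(q_2-q_3)\le\big(A_1+\max(0,-q_1)\big)E_1.$$
Because $q_2=q_3$ initially, $E_1(0)\le4m^2$. By (18)–(19), it follows that $E_1\le240m^2$ and $A_2A_3=e^{-Y_1}\le(1+o(1))m^2$. Thus
$$(A_2+A_3)^2\le D^2+4A_2A_3<(16m)^2.$$
This improves the assumed bound. As $x'$ is bounded, the solution exists and satisfies all these estimates on the whole of $[0,T]$.

*The dwell time.* For $\tau\ge12\log n$ we have $q_1=q_2+q_3+2x_1'=o(1)$, and so $\Lambda-\frac34q_1=1+o(1)$. Equation (7) then gives $q_1=O(m^2+A_1)$, whose integral up to time $T$ is $O(1)$. Using (19) for the earlier times, we obtain
$$Y_1(\tau)\le Y_1(0)+60\log n\qquad(0\le\tau\le T).$$
By Lemma 6,
$$I_1\ge T\,n^{-30}e^{-Y_1(0)/2}\ge\tfrac12n^{12}\ge n.$$
∎

## 5 Response to a small instantaneous perturbation

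We now fix any solution satisfying (4). We will perturb its velocity at a late time so as to obtain a prepared family. In this section, $o(\cdot)$ refers to $s\to\infty$.

Since $V\le\Lambda^2/3$, assumption (4) gives $\sum_iN_i^2\le\frac13+o(1)$. Dividing (7) by $\Lambda^2$ gives $Q_i(1-\frac34Q_i)\ge-o(1)$. Hence, for large $s$,
$$N_i\le1,\qquad-o(1)\le Q_i\le\tfrac43+o(1). \tag{20}$$

### 5.1 Timing of the perturbation

We first show that passages occupy a vanishing fraction of the time $s$.

**Lemma 8.** *We have $\int^S\sum_iN_i^2\,ds=o(S)$ and $\log\Lambda=o(s)$.*

*Proof.* Put $u=x_1'/\Lambda=Q_1-1$ and $\hat V=V/\Lambda^2=\sum_iN_i^2+o(1)$. Then
$$\frac{d\log\Lambda}{ds}=-\hat V,\qquad\frac{dN_1}{ds}=N_1(u+\hat V),\qquad\frac{du}{ds}=(\epsilon_2N_2-\epsilon_3N_3)^2-N_1^2+u\hat V.$$
Fix $\kappa\in(0,1]$. By (4), $N_1^\kappa N_h^2\to0$ for $h\ne1$. Using (20), we find
$$\frac{d}{ds}\big(N_1^\kappa u\big)=\kappa N_1^\kappa u^2-N_1^{2+\kappa}\big(1-(1+\kappa)u\big)+o(1)\le\kappa-\tfrac14N_1^3+o(1).$$
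Since $N_1^\kappa u$ is bounded, $\limsup S^{-1}\int^SN_1^3\,ds\le4\kappa$. As $\kappa$ is arbitrary, the average of $N_1^3$ tends to zero. By Hölder's inequality, so does the average of $N_1^2$. The same argument applies to $N_2$ and $N_3$. The equation for $\log\Lambda$ gives the second claim. ∎

**Lemma 9.** *There is a $c>0$ such that $\min_iY_i\ge cs$ for arbitrarily large values of $s$.*

*Proof.* By (20) and Lemma 8, $x_i\le o(s)$ for each $i$. Hence $-o(s)\le Y_i\le s+o(s)$.

Suppose the claim fails, so that $\min_iY_i=o(s)$. Since $\sum_iY_i=2s$, the other two components equal $s+o(s)$. By continuity the minimizing index is eventually constant, say $1$. Then $A_1=e^{Y_1-s}=O(e^{-s/2})$. By (5) and (20),
$$\left|\frac{dq_1}{ds}\right|\le6A_1,\qquad\frac{d\Lambda}{ds}=-\frac V\Lambda\le4A_1.$$
Thus $q_1=q_\infty+O(e^{-s/2})$ for some constant $q_\infty$, and $\Lambda$ is bounded above.

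Now consider $dY_1/ds=q_1/\Lambda$. If $q_\infty\ne0$, this derivative is eventually bounded away from zero, contradicting $Y_1=o(s)$. If $q_\infty=0$, it is integrable by Lemma 8, so $Y_1$ converges. Then $N_2N_3=e^{-Y_1}/\Lambda^2$ is bounded away from zero, contradicting (4). ∎

### 5.2 Effects at earlier times

**Lemma 10.** *Fix $\gamma>0$. At the time when $s=S$, keep $x$ fixed and change $x'$ by at most $\Lambda e^{-\gamma S}$. For large $S$, the resulting solution of (1) extends back to $\tau=0$. Its data there converge to the original data as $S\to\infty$, uniformly over all such perturbations.*

*Proof.* Let $\zeta(\tau)$ be the difference of the two solutions. The quantities $A_i$, $N_i$, $\Lambda$ and $s$ will refer to the original solution. While $|\zeta|\le1$, Equation (1) gives $|\zeta''|\le C(\sum_iA_i^2)|\zeta|$.

Put $\eta=\gamma/2$ and
$$F=|\zeta|+\frac{|\zeta'|}{\eta\Lambda}.$$
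Since $|\Lambda'|\le3\sum_iA_i^2$, we have almost everywhere
$$\left|\frac{dF}{ds}\right|\le\Big(\eta+C_\eta\sum_iN_i^2\Big)F.$$
At $s=S$ we have $F\le e^{-\gamma S}/\eta$. Gronwall's inequality, applied backward, and Lemma 8 give $F\le e^{-\gamma S/2+o(S)}$. In particular, $|\zeta|$ never reaches $1$, and the estimate holds back to $\tau=0$. ∎

### 5.3 Effects at later times

**Lemma 11.** *Let $U\subset\mathcal M$ be a neighborhood of the data of our solution, let $z$ be a triple, and let $M>0$. Then there are a chain of size $n>M$, with $w^l=z$ for some $l\ge1$, and a family of solutions with data in $U$, with the following property. At a common time at which $s>M$, their states form, after rescaling, a prepared family for the chain.*

*Proof.* Take a large value $S$ of $s$ from Lemma 9. Rescale so that $\Lambda=1$ at that time. By Lemma 8 this changes $x$ by $o(S)$, so now
$$cS/2\le Y_1,Y_2,Y_3\le3S.$$
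Let $A_i$ be the largest of the $A_h$. By (7), every $q_h\ge-4e^{-cS/2}$. By (20), $q_j+q_k\ge\frac23-o(1)$.

Choose a power of two $n_0\in[e^{cS/100},2e^{cS/100})$, and put
$$v_h=\sqrt{\max(q_h,0)}+10/n_0\quad(h=j,k),\qquad v=v_j+v_k\in[\tfrac12,3].$$
Apply Lemma 4 with $\xi=v_j/v$, and let $n$ be the size of the resulting chain. For $|\nu|\le n^{-5}$ define
$$\tilde q_h=\frac{v^2}{n^2}\big((1+\nu)a^0_h+(1-\nu)b^0_h\big)^2\qquad(h=j,k).$$
Then $|\sqrt{\tilde q_h}-v_h|\le7/n_0$. Consequently
$$\tilde q_h>\max(q_h,0),\qquad\tilde q_h-q_h=O(1/n_0).$$
Since $q_j$ and $q_k$ are not both negative, $\tilde q_j\tilde q_k>q_jq_k\ge V$.

Keep $x$ fixed, and replace the velocity by
$$\tilde x_i'=\pm\sqrt{\tilde q_j\tilde q_k-V},\qquad\tilde x_j'=-\tilde q_k-\tilde x_i',\qquad\tilde x_k'=-\tilde q_j-\tilde x_i'.$$
Here the sign is that of $x_i'$, and is taken positive if $x_i'=0$. By (6), the new data satisfy the constraint and $|\tilde x'-x'|=O(n_0^{-1/2})$. They depend continuously on $\nu$.

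The size of this perturbation relative to $\Lambda$ is unaffected by rescaling. Lemma 10, with $\gamma=c/300$, therefore shows that for large $S$ all the perturbed solutions have data in $U$.

Finally, rescale by $\lambda=n^2/v^2$. This gives (11), and lowers each $Y_h$ by an amount between $0$ and $5\log n$. For large $S$ we have $45\log n\le cS/2$ and $3S\le n$, so (10) holds as well. Both $n$ and $S$ can be taken larger than $M$. ∎

## 6 Asymptotic behavior of generic solutions

We can now prove the three parts of Theorem 2.

*Proof of Part 1.* For $M>0$, the set $\{I_1>M\}$ is open in $\mathcal M$, by continuous dependence on compact time intervals.

To see that it is dense, let $U\subset\mathcal M$ be open and nonempty. By Theorem 1, $U$ contains data satisfying (4). Apply Lemma 11 with $z=(2,3,5)$. The resulting chain has $L\ge3$ and ends as in (17). By Lemma 7 and Remark 3, one member of the family has $I_1\ge n>M$.

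None of our estimates depends on the signs $\epsilon_i$, so we may permute the indices and obtain the same conclusion for $I_2$ and $I_3$. The intersection of the sets $\{I_i>M\}$, over all $i$ and all positive integers $M$, is residual. ∎

*Proof of Part 2.* Let $e_i$ be the left invariant vector fields dual to the $\omega^i$. The curve $\tau\mapsto\big(t(\tau),\,p\exp(\theta(\tau)e_i)\big)$ is timelike and past directed whenever $|\theta'|<e^{-Y_i/2}$. By Part 1, such a curve can achieve any prescribed change in $\theta$, starting at any time.

The three subgroups $\exp(\mathbb Re_i)$ generate $G$. Concatenating finitely many such curves therefore leads from any event to the world line of any point of $G$.

In $SU(2)$, every element has the Euler form $\exp(\theta_1e_1)\exp(\theta_2e_2)\exp(\theta_3e_1)$ with all $|\theta_h|\le4\pi$. Starting at the time of the given event, choose three consecutive $\tau$-intervals that contribute more than $4\pi$ to $I_1$, $I_2$ and $I_1$, respectively. Every point of the slice at the end of the third interval lies in the past of the event. ∎

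*Proof of Part 3.* Let $z$ be a triple with leading index $i$ and $z_j\ne z_k$. Let $\mu$ be a rational number strictly between $(z_j-z_k)^2$ and $(z_j+z_k)^2$. Let $p\in\mathcal A$ be the normalization of the state
$$(q_i,q_j,q_k)=(\mu,z_j^2,z_k^2),\qquad A_j=A_k=0,$$
with $A_i>0$ determined by (6). These points $p$ form a countable dense subset of $\mathcal A$.

For $M>0$, consider the set of data whose solutions satisfy $|(N,Q)-p|<1/M$ at some time with $s>M$. This set is open. To prove density, apply Theorem 1 and Lemma 11, so that $z=w^l$ with $1\le l<L$ and $n$ as large as we wish.

By Lemma 5(b), $q_i$ passes from $(z_j+z_k)^2+o(1)$ to $(z_j-z_k)^2+o(1)$ during stage $l$, where now $o(1)$ refers to $n\to\infty$. It therefore takes the value $\mu$. At that moment
$$q_j=z_j^2+o(1),\qquad q_k=z_k^2+o(1),\qquad A_j,A_k\le\sigma.$$
By (6), the normalized state is $p+o(1)$. The set is therefore dense. Intersecting over all $p$ and all positive integers $M$, and with the set from Part 1, completes the proof. ∎

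## 7 Discussion

### 7.1 Sensitivity and steering

The proof rests on a separation of two rates. A solution spends almost all of its time near equilibria, so perturbations grow more slowly than any exponential in $s$ (Lemma 10). At suitably chosen times, however, the errors of the piecewise linear description are exponentially small (Lemma 9). A perturbation of intermediate size is invisible in the initial data, yet large enough to select the subsequent chain.

As in the iris system [13], the response appears in a dwell time. There, the time spent near a hyperbolic saddle is logarithmic in the distance from its stable manifold. Here the Taub point is not hyperbolic, and the dwell time obtained in Lemma 7 is proportional to $m^{-2}$. This stronger divergence overcomes the smallness of the integrand in (3).

### 7.2 Comparison to the almost everywhere result

Theorem 2 is consistent with Brehm's theorem [4], which implies that our residual set has Lebesgue measure zero. Solutions with horizons and solutions without them are thus both dense. No observation of the initial data with finite precision can distinguish them, and no open set of data has either property.

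The causal decoupling of spatial points near a singularity, often called asymptotic silence [8], is part of the general picture of Belinskii, Khalatnikov and Lifshitz. In types VIII and IX it holds generically in the sense of measure and fails generically in the sense of category. A precise conjecture about generic singularities must therefore say which sense is intended.

### 7.3 Beyond vacuum and homogeneity

We have treated only homogeneous vacuum solutions. The proof relies on the conservation of $q_j$ and $q_k$ during a passage, up to very small errors, and matter would add further terms to (5). We have not determined the Hausdorff dimension of the set of horizon-free solutions. Nor do we know whether inhomogeneous vacuum spacetimes on the three-sphere can mix in the same way.
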